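\documentclass{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}\newcommand{\cL}{\mathscr L}
\newcommand{\cS}{\mathscr S}\newcommand{\cX}{\mathscr X}
\DeclareMathOperator{\As}{As}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\PGL}{PGL}\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title{Twisted triple product $L$-values and Bloch--Kato Selmer groups}
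\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Bloch--Kato conjecture in analytic rank zero for irreducible twisted triple products $\As(g)\otimes f$ of Hilbert newforms with trivial central characters and balanced weights. The totally real base field, the balanced weights and the levels are arbitrary. The only condition on $p$ is that the quadratic extension carrying $g$ is not contained in the field cut out by the $p$-adic representation of $f$. In particular $p$ may be $2$, non-ordinary, residually reducible or a divisor of the levels. We deduce a theorem for $\Sym^2(h)\otimes f$ that holds at every prime.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The study of diagonal cycles begun by Darmon and Rotger \cite{DR} aims to pass from central $L$-values to Mordell--Weil and Selmer groups. Fornea \cite{Fo} took up the group $\mathrm{Res}_{L\times F/F}\mathrm{GL}_2$, where $L$ is a totally real quadratic extension of a totally real field $F$. He constructed a twisted triple product $p$-adic $L$-function and, for $F=\Q$, related it to generalized Hirzebruch--Zagier cycles of balanced weights. His application to Selmer groups rests on the work of Liu \cite{Liu}. It is therefore confined to $F=\Q$, to weight two and to large primes.

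Here we treat the rank zero case of the Bloch--Kato conjecture throughout the balanced range and over any $F$. We now describe the results. Throughout, $p$ is a prime and an isomorphism $\mathbb C\cong\overline\Q_p$ is fixed. We write $E$ for a large finite extension of $\Q_p$, $O$ for its ring of integers, $\Gamma_F$ for the absolute Galois group of $F$ and $\chi$ for the $p$-adic cyclotomic character.

\subsubsection*{The Selmer group}
Let $g$ and $f$ be Hilbert newforms over $L$ and $F$ with trivial central characters. Their weights $(m_\mu)_\mu$ and $(k_\tau)_\tau$ are even integers $\ge2$ indexed by the real places. Let $\pi,\sigma$ be the associated unitary cuspidal representations, put $\Pi=\pi\otimes\sigma$, and let $L(s,\Pi,r)$ be the twisted triple product $L$-function, as in \cite[\S3.1]{Fo}. Normalize the Galois representations $V_g,V_f$ to have determinant $\chi$. With $\As$ denoting tensor induction from $\Gamma_L$ to $\Gamma_F$, set
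\[
W=\As(V_g)(-1),\qquad V=W\otimes V_f .
\]
Then $V\cong V^\vee(1)$ has dimension $8$. Bloch and Kato \cite{BK} predict that $\dim H^1_f(F,V)$ is the order of vanishing of $L(s,\Pi,r)$ at $s=\frac12$.

\begin{definition}
The weights are \emph{balanced} if, whenever $\mu,\mu'$ are the two places above a real place $\tau$ of $F$, each of $m_\mu,m_{\mu'},k_\tau$ is smaller than the sum of the other two.
\end{definition}

\begin{theorem}\label{A}
Suppose that the weights are balanced, that $V$ is absolutely irreducible, and that $L$ is not contained in the field $F(V_f)$ cut out by $V_f$. Then
\[
L(\tfrac12,\Pi,r)\ne0\quad\Longrightarrow\quad H^1_f(F,V)=0 .
\]
\end{theorem}

\begin{remark}
The representation $V$ is absolutely irreducible if $g$ has no complex multiplication and is not a twist of its $\mathrm{Gal}(L/F)$-conjugate (Lemma \ref{eig}). The condition on $L$ holds if $L/F$ ramifies at a prime dividing neither $p$ nor the level of $f$. So one ramified prime outside that level leaves at most one exceptional $p$, and two of different residue characteristics leave none.
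\end{remark}

\begin{corollary}
Let $A$ be an elliptic curve over a real quadratic field $L$, without complex multiplication and not geometrically isogenous to its conjugate. Let $A'$ be any elliptic curve over $\Q$. If the central value of the associated twisted triple product $L$-function is non-zero, then
\[
H^1_f\big(\Q,\As V_p(A)(-1)\otimes V_p(A')\big)=0
\]
for every prime $p$ with $L\not\subset\Q(A'[p^\infty])$.
\end{corollary}
\begin{proof}
Both curves are modular \cite{BCDT,FLS}, and the triple $(2,2,2)$ is balanced. By Faltings' isogeny theorem $V_p(A)$ is not a twist of its conjugate, so Theorem \ref{A} applies.
\end{proof}

\subsubsection*{Symmetric squares}
When $g$ is a base change we are free to choose $L$, and no prime has to be excluded. For a newform $h$ over $F$ put $\Ad V_h=(\Sym^2V_h)(-1)$.

\begin{theorem}\label{B}
Let $f,h$ be Hilbert newforms over $F$ with trivial central characters and weights $(k_\tau)$, $(k'_\tau)$, where $k_\tau<2k'_\tau$ for all $\tau$. Suppose that $h$ has no complex multiplication, and that the twist of $f$ by some totally even character of order at most $2$ has root number $+1$. If $L(\frac12,\Ad h\times f)\neq0$, then $H^1_f(F,\Ad V_h\otimes V_f)=0$ for every prime $p$.
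\end{theorem}

The case $h=f$ is allowed. The root number hypothesis holds if $f$ has root number $+1$ or is square-integrable at some finite place.

\subsubsection*{The method and earlier work}
The closest result is Liu's \cite[Theorems 1.3 and 1.4]{Liu}. It treats $F=\Q$ and elliptic curves without complex multiplication, under coprimality and square-freeness conditions on the conductors, for all but finitely many $p$. Liu conjectures the conclusion for arbitrary pairs of elliptic curves and all $p$. In Remark 1.6 he suggests that his method could be pushed in that direction at a high technical cost. Related theorems in minimal weight, under conditions on $p$, are proved in \cite{Liu2,LTXZZ,Pe,Wa}.

We follow the level raising strategy of Bertolini and Darmon \cite{BD} in the form given to it by Liu. A Shimura curve with bad reduction at an auxiliary prime $q$ is mapped to a Shimura surface with good reduction, and is paired with supersingular cycles. From Nekov\'a\v r \cite{Ne1} we take the use of Frobenius elements close to a complex conjugation, with errors bounded independently of $q$. Passing to a limit along a sequence of auxiliary primes is in the spirit of \cite{Sw}.

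Three steps account for the generality.
\begin{itemize}
\item We determine the reduction of the map from the curve to the surface by a degree count and a rigidity argument, with no moduli description of the map (Proposition \ref{red}).
\item We turn an arbitrary Hecke eigenfunctional modulo $p^n$ into a Galois-equivariant map, using a trace identity of the kind found in \cite{BLR} (Theorem \ref{rec}). Multiplicity one, Ihara's lemma and explicit test vectors are not needed.
\item We verify the local condition at $p$ only in the limit, by a theorem of Tong Liu \cite{TL}.
\end{itemize}
We prove nothing about unbalanced weights, non-trivial central characters, positive analytic rank or the converse implication.

\section{Automorphic forms}

\subsection{Galois representations}
Frobenius elements are arithmetic. At a prime $v$ away from the level, $T_v$ denotes the sum over the neighbours in the Bruhat--Tits tree, and $a_v(f)$ is its eigenvalue on $\sigma$. If also $v\nmid p$, then $\Fr_v$ has characteristic polynomial $x^2-a_v(f)x+\mathrm Nv$ on $V_f$. We use the same conventions for $g$.

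The representations $V_f,V_g$ are absolutely irreducible, totally odd and de Rham. Their Weil--Deligne representations at all finite places are given by the local Langlands correspondence and are pure of weight $-1$; see \cite{Bl,Ca,Sa,Sk}. Hence $V$ is semisimple and pure of weight $-1$ at every finite place. This gives
\begin{equation}\label{pure}
H^1(F_v,V)=0\quad(v\nmid p),\qquad H^1_f(F_v,V)=H^1_g(F_v,V)\quad(v\mid p),
\end{equation}
and the same holds for direct summands of $V$.

\begin{lemma}\label{eig}
\textup{(i)} If $\gamma\in\Gamma_F\smallsetminus\Gamma_L$, its eigenvalues on $W$ have the form $1,-1,\nu,\nu^{-1}$, and $\tr(\gamma|W)=\tr(\gamma^2|V_g)/\chi(\gamma)$.

\textup{(ii)} If $g$ has no complex multiplication and is not a twist of its conjugate, then $V$ is absolutely irreducible.
\end{lemma}
\begin{proof}
(i) The element $\gamma$ acts on $\As V_g=V_g\otimes V_g$ by $x\otimes y\mapsto\gamma^2y\otimes x$. Its eigenvalues are the two eigenvalues of $\gamma^2$ on $V_g$ together with the two square roots of their product $\chi(\gamma)^2$.

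(ii) By Goursat's lemma, $\Gamma_L$ has Zariski dense image in $\PGL_2\times\PGL_2$ under $V_g$ and its conjugate. So $\Gamma_F$ has Zariski dense image in $\mathrm O(W)$, and $\End W$ is a sum of absolutely irreducible representations of dimensions $1,6,9$. None of them occurs in $\Ad V_f$. Therefore $\End_{\Gamma_F}V=\Hom_{\Gamma_F}(\End W,\End V_f)$ is one-dimensional.
\end{proof}

\subsection{Central $L$-values and period integrals}
Until the proof of Theorem \ref{main} is complete, we assume that the weights are balanced and that $L(\frac12,\Pi,r)\ne0$.

For a quaternion algebra $B/F$ consider the $F$-groups
\[
H=B^\times/F^\times\ \subset\ G=(B\otimes_FL)^\times/L^\times .
\]
Let $\A^\infty$ be the finite adeles of $F$. The weight of $g$ determines the representation $\bigotimes_\mu(\Sym^{m_\mu-2}\otimes\det^{1-m_\mu/2})$ of $G(F\otimes\Q_p)$ over $E$. The weight of $f$ likewise determines a representation of $H(F\otimes\Q_p)$. For a compact open subgroup $U=\prod_vU_v$ of $G(\A^\infty)$ and a $U_p$-stable lattice $\Lambda_g$ in the first representation, put
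\[
\cA_G=\{\phi:G(F)\backslash G(\A^\infty)\to\Lambda_g\ \mid\ \phi(xu)=u_p^{-1}\phi(x)\text{ for }u\in U\}.
\]
Define $\cA_H$ in the same way from $U_H=U\cap H(\A^\infty)$ and a lattice $\Lambda_f$.

\begin{proposition}\label{period}
One can choose $B$ totally definite, $U$ neat, lattices $\Lambda_g,\Lambda_f$, and
\begin{itemize}
\item a map $\pr:\Lambda_g\to\Lambda_f$ induced by an $H$-equivariant linear map,
\item a $\pi$-isotypic vector $\phi_g\in\cA_G$,
\item a linear form $\varphi:\cA_H\to O$ factoring through the $\sigma$-isotypic part,
\end{itemize}
such that $\mathcal P:=\varphi(\pr\circ\,\phi_g|_H)\neq0$.
\end{proposition}
\begin{proof}
By \cite[Theorem 1.1]{PSP}, there is a quaternion algebra $B$ such that $\Pi$ transfers to $G\times H$ and the period over $H(F)\backslash H(\A_F)$ is non-zero on the transfer. Three discrete series of $\mathrm{GL}_2(\mathbb R)$ of balanced weights carry no invariant trilinear form \cite[\S9]{Pr}. So $B$ is totally definite.

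Integration over the compact group $H(F\otimes\mathbb R)$ produces the invariant pairing between the two weight representations, which is the map $\pr$. What remains is a finite sum, pairing the restriction of an algebraic modular form in $\pi$ with an algebraic modular form in $\sigma$. Let $\varphi$ be the pairing with the latter. Now transport everything to $\overline\Q_p$, shrink the level and clear denominators.
\end{proof}

We fix these data. We also fix a finite set $\Sigma$ of rational primes containing $2$, $p$ and the primes ramified in $L$, such that at all places not above $\Sigma$ the algebra $B$ is split and $U_v=\PGL_2(\mathcal O_L\otimes\mathcal O_{F,v})$.

\section{Geometric theory}

\subsection{The diagonal morphism}
Fix a real place $\tau$ of $F$. Let $D/L$ be the quaternion algebra that has the same finite invariants as $B\otimes L$ and whose split real places are the two above $\tau$. We fix an isomorphism between the finite adeles of $D$ and those of $B\otimes L$. Let $S$ be the Shimura surface of level $U$ for $D^\times/L^\times$. It is defined over $F$, embedded in $\mathbb R$ by $\tau$. It is projective unless $F=\Q$ and $D=\mathrm M_2(L)$.

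\begin{definition}
A prime $q$ of $F$ is \emph{good} if it is inert in $L$ and its norm is a prime number $\ell\notin\Sigma$.
\end{definition}

Let $q$ be good, and let $B'$ be obtained from $B$ by changing the invariants at $\tau$ and $q$. Since $q$ is inert, $B'\otimes L\cong D$. By the Skolem--Noether theorem, some $x\in G(\A^\infty)$ conjugates $B'_v$ to $B_v$ for all finite $v\neq q$ and conjugates the units of the maximal order of $B'_q$ into $U_q$.

Let $X$ be the Shimura curve for $B'^\times/F^\times$ whose level is given by these units at $q$ and corresponds to $U_H$ elsewhere. The inclusion $B'\subset D$, followed by translation by $x$, gives a morphism over $F$
\[
\zeta:X\longrightarrow S .
\]
The curve depends on $q$, but the surface does not.

Shrinking the levels away from $\ell$, we obtain towers over $X$ and $S$ with actions of $H(\A^{\infty,\ell})$ and $G(\A^{\infty,\ell})$. The morphism $\zeta$ lifts to an $H(\A^{\infty,\ell})$-equivariant map of towers. Hence $\Lambda_g$ and $\Lambda_f$ define local systems $\cL_g$ on $S$ and $\cL_f$ on $X$, and we have a map $\pr:\zeta^*\cL_g\to\cL_f$.

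Put $U_\ell=\prod_{v\mid\ell}U_v$, $\Delta_G=G(F)\cap U_\ell$ and $\Delta_H=H(F)\cap U_\ell$. By weak approximation,
\[
Z_G:=\Delta_G\backslash G(\A^{\infty,\ell})=G(F)\backslash G(\A^\infty)/U_\ell ,
\]
and similarly for $Z_H$. The trees at $q$ give each point of $Z_H$ exactly $\ell+1$ distinct \emph{neighbours}, and each point of $Z_G$ exactly $\ell^2+1$. No point is its own neighbour. The natural map $\iota:Z_H\to Z_G$ sends neighbours to neighbours.

\begin{lemma}\label{rigid}
The map $\iota$ is the only $H(\A^{\infty,\ell})$-equivariant map $Z_H\to Z_G$.
\end{lemma}
\begin{proof}
Suppose that such a map sends the class of $1$ to the class of $y$. Then $j(\delta)=y\delta y^{-1}$ lies in $\Delta_G$ for all $\delta\in\Delta_H$. The equations $y'\delta y'^{-1}=j(\delta)$ define a non-empty $F$-subvariety of $G$. It is a single rational point, because $\Delta_H$ is Zariski dense in $H$ and the centralizer of $H$ in $G$ is trivial. Thus $y$ comes from $G(F)$.

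Taking closures at $\ell$ gives $yU_{H,\ell}\,y^{-1}\subset U_\ell$. Let $v'\mid v\mid\ell$ be places of $L$ and $F$. The group $\PGL_2(\mathcal O_{F,v})$ fixes the standard vertex of the tree of $\PGL_2(L_{v'})$ and none of its neighbours, so it fixes no other vertex. Hence $y\in U_\ell$, that is, $y\in\Delta_G$.
\end{proof}

\subsection{Integral models}
Let $R$ be the strict henselization of $\mathcal O_{F,q}=\Z_\ell$ and let $K$ be its fraction field. A subscript $0$ denotes the geometric special fibre. We use the following two known results.

\begin{theorem}[\v Cerednik--Drinfeld uniformization; see \cite{BZ,Va} and {\cite[\S1]{Ne1}}]\label{CD}
The tower over $X$ extends to a tower of regular semistable projective curves over $\Z_\ell$ with finite \'etale transition maps. It carries commuting actions of $H(\A^{\infty,\ell})$ and of the Atkin--Lehner involution $w$ at $q$. In the limit:
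\begin{enumerate}
\item The components of the geometric special fibre are projective lines $C_i(z)$, indexed equivariantly by $i\in\{1,2\}$ and $z\in Z_H$.
\item The lines $C_1(z)$ and $C_2(z')$ meet, in one point, when $z,z'$ are neighbours. There are no other intersections.
\item The group $\Delta_H$ acts on $C_i(1)$ through its surjection onto $\PGL_2(\F_\ell)$.
\item Both $\Fr_q$ and $w$ exchange $C_1(z)$ and $C_2(z)$.
\end{enumerate}
\end{theorem}

\begin{theorem}[{\cite{Ki}; \cite[Theorem 5.2 and \S6]{TX}}]\label{GO}
The tower over $S$ extends equivariantly to a tower of smooth schemes over $\Z_\ell$ with finite \'etale transition maps, projective if $S$ is. On the geometric special fibres there are a Kodaira--Spencer decomposition $\Omega^1=\xi_1\oplus\xi_2$ into line bundles and smooth proper divisors $Y_1,Y_2$, compatible in the tower, with
\[
2[Y_1]=\ell\xi_2-\xi_1,\qquad 2[Y_2]=\ell\xi_1-\xi_2\qquad\text{in }\mathrm{Pic}\otimes\Q .
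\]
In the limit, $Y_i$ is a $G(\A^{\infty,\ell})$-equivariant $\PP^1$-bundle over $Z_G$. Its fibres $P_i(y)$ have self-intersection $-2\ell$.
\end{theorem}

The $Y_i$ are the zero loci of the partial Hasse invariants. Tian and Xiao work with $D^\times$, and we have divided by the centre. Since $q$ is good, we are in the case where the two split real places form a single Frobenius orbit.

Write $\cX$ and $\cS$ for the models of $X$ and $S$ over $R$, and $\omega$ for the relative canonical bundle of $\cS$. Adjunction and the relation $2[Y_1+Y_2]=(\ell-1)\omega$ give
\begin{equation}\label{deg}
\omega\cdot P_i(y)=2\ell-2,\qquad Y_2\cdot P_1(y)=(\ell-1)^2+2\ell=\ell^2+1 .
\end{equation}

\subsection{Reduction of the diagonal morphism}

\begin{lemma}\label{rat}
The image of a non-constant morphism $\PP^1\to\cS_0$ is a fibre of $Y_1$ or of $Y_2$.
\end{lemma}
\begin{proof}
By L\"uroth's theorem we may assume that the morphism is birational onto its image. Then the pullback of some $\xi_i$ maps non-trivially to $\Omega^1_{\PP^1}$, so it has negative degree. Let $a,b$ be the degrees of the pullbacks of $\xi_1,\xi_2$. If the image is not contained in $Y_1\cup Y_2$, then $\ell b\ge a$ and $\ell a\ge b$. This forces $a,b\geq0$, a contradiction.
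\end{proof}

\begin{proposition}\label{red}
The morphism $\zeta$ extends to the towers of integral models. After renumbering $Y_1,Y_2$ if necessary, it maps $C_i(z)$ isomorphically onto $P_i(\iota z)$. Moreover, $P_1(y)$ meets $P_2(y')$ exactly when $y,y'$ are neighbours, and then transversally in one point.
\end{proposition}
\begin{proof}
Blow up closed points of $\cX$ until $\zeta$ extends to a morphism from the resulting surface $\cX'$ to a projective compactification of $\cS$. This morphism lands in $\cS$. That needs an argument only when $S$ is a Hilbert modular surface. In that case each closed point of $\cX'_0$ is the specialization of a closed point of $X_K$. The corresponding abelian surface has quaternionic multiplication, hence potentially good reduction.

Every component $C$ of $\cX'_0$ is a projective line. Let $m_C\ge1$ be its multiplicity, and let $d(C)$ be the degree of $\zeta$ from $C$ onto its image, with $d(C)=0$ if $C$ is contracted. By Lemma \ref{rat} and \eqref{deg},
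\[
\deg\zeta^*\omega=(2\ell-2)\sum_C m_Cd(C).
\]
On the generic fibre, complex uniformization shows that $\zeta^*\omega$ has twice the degree of $\Omega^1_X$. Let $n$ be the number of components of $\cX_0$. The dualizing sheaf of $\cX$ has degree $\ell-1$ on each of them. Comparing the two fibres, we get
\begin{equation}\label{count}
\sum_Cm_Cd(C)=n .
\end{equation}

Suppose that $\zeta$ is undefined at some point of $\cX$. The locus of indeterminacy is compatible with the finite \'etale transition maps, and in the limit it is stable under $H(\A^{\infty,\ell})$. Every orbit of $\PGL_2(\F_\ell)$ on $\PP^1(\overline\F_\ell)$ has at least $\ell+1$ elements. So for some $i$ the locus meets every component of type $i$ in at least $\ell+1$ points. There are $n/2$ such components in $\cX_0$, and they are disjoint. Since $\cX$ is normal, above each point of indeterminacy lies an exceptional curve that is not contracted. The left side of \eqref{count} is then at least $(\ell+1)n/2>n$, which is impossible. Thus we may take $\cX'=\cX$.

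The function $d$ is invariant under $H(\A^{\infty,\ell})$ and under Frobenius. Together these permute the components transitively, so \eqref{count} gives $d=1$. Hence $C_i(z)$ maps isomorphically onto some $P_{j(i)}(y)$, with $y$ depending equivariantly on $z$. By Lemma \ref{rigid}, $y=\iota z$. If $z,z'$ are neighbours, then $P_{j(1)}(\iota z)$ meets $P_{j(2)}(\iota z')$ although $\iota z\neq\iota z'$. Therefore $j(1)\neq j(2)$, and we renumber so that $j(i)=i$.

We have just found a pair of neighbours $y,y'$ such that $P_1(y)$ meets $P_2(y')$. The group $G(\A^{\infty,\ell})$ is transitive on ordered pairs of neighbours, because $\Delta_G$ surjects onto $\PGL_2(\F_{\ell^2})$. So $P_1(y)$ meets $P_2(y')$ for all $\ell^2+1$ neighbours $y'$ of $y$. By \eqref{deg} these points account for the whole intersection with $Y_2$.
\end{proof}

\section{A reciprocity law}

\subsection{\'Etale realization of modular forms}
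Put $\mathbf H=H^2(S_{\overline F},\cL_g(1))$. Let $\mathbf H_g\subset\mathbf H$ be the preimage of the $\pi$-isotypic part of $\mathbf H\otimes E$. We use the following standard facts.
\begin{itemize}
\item The representation $\mathbf H_g\otimes E$ is a sum of copies of $W$, and it lifts equivariantly to compactly supported cohomology \cite{BL,Re,Ne2}.
\item The group $H^1(S_{\overline F},\cL_g)$ is finite \cite{MS,Ha}.
\item Put $N=H^1(X_{\overline F},\cL_f(1))$. Then $N\otimes\overline\Q_p$ is a sum of representations $V_{f'}$, on which $T_v$ acts by $a_v(f')$. Here $f'$ runs over newforms of the same weight as $f$ that occur on $X$ \cite{Ca}.
\end{itemize}
We write $N'$ for the quotient of $N$ by its torsion.

Let $q$ be good and choose a place of $\overline F$ above it. Smooth and proper base change gives
\[
\mathbf H=H^2(\cS,\cL_g(1))=H^2(\cS_0,\cL_g(1));
\]
if $S$ is not proper one uses a toroidal compactification. Theorem \ref{CD} gives $H^2(\cX,\cL_f(1))=\cA_H\oplus\cA_H$, where $\Fr_q$ and $w$ both exchange the summands. For $\epsilon=\pm1$ define
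\[
\varphi_\epsilon(a,b)=\varphi(a)+\epsilon\varphi(b),\qquad
\Theta_q=\varphi_\epsilon\circ\pr\circ\,\zeta^*:\mathbf H_g\longrightarrow O .
\]

\begin{lemma}\label{theta}
We have $\Theta_q\circ\Fr_q=\epsilon\Theta_q$. There is an element $z_q\in\mathbf H_g$ with
\[
\Theta_q(z_q)=2\ell\,\big(\epsilon\tr(\Fr_q|W)-2\big)\,\mathcal P .
\]
\end{lemma}
\begin{proof}
The first claim holds because $\zeta^*$ commutes with $\Fr_q$ and $\varphi_\epsilon(b,a)=\epsilon\varphi_\epsilon(a,b)$.

Both $H^0(Y_i,\cL_g)$ and $H^2(Y_i,\cL_g(1))$ are equal to $\cA_G$. Let $\mathfrak q=q\mathcal O_L$. By Theorem \ref{GO} and Proposition \ref{red}, the Gysin map $\cA_G^2\to\mathbf H$ followed by restriction to $Y_1\sqcup Y_2$ is
\[
\begin{pmatrix}-2\ell&T_{\mathfrak q}\\T_{\mathfrak q}&-2\ell\end{pmatrix}.
\]
Let $z_q$ be the Gysin image of $(\phi_g,\epsilon\phi_g)$. It lies in $\mathbf H_g$ by strong multiplicity one. Its restriction is $(\epsilon a_{\mathfrak q}(g)-2\ell)(\phi_g,\epsilon\phi_g)$. By Proposition \ref{red} again, $\Theta_q(z_q)=2(\epsilon a_{\mathfrak q}(g)-2\ell)\mathcal P$. Finally, $a_{\mathfrak q}(g)=\ell\tr(\Fr_q|W)$ by Lemma \ref{eig}(i).
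\end{proof}

\begin{lemma}\label{tors}
There is an integer $b$, independent of $q$, such that $p^b$ kills the torsion of $N$ and of $H^2(X_{\overline F},\cL_f)$.
\end{lemma}
\begin{proof}
If all $k_\tau=2$, both groups are torsion-free. Otherwise, strong approximation shows that the geometric monodromy group of each component of $X$ contains the intersection of $U_{H,p}$ with the image of the norm one elements of $B\otimes\Q_p$. This open subgroup does not depend on $q$. Its coinvariants on $\Lambda_f$ and its invariants on $\Lambda_f\otimes E/O$ are finite. Their exponents bound those of $H^2$ and of the torsion of $H^1$ respectively.
\end{proof}

\subsection{Hirzebruch--Zagier classes}
Fix an absolutely irreducible subrepresentation $W'\subset W$ of dimension at least $3$. Let $M\subset\mathbf H_g$ be a torsion-free $\Gamma_F$-stable submodule that spans the $W'$-isotypic part. The inclusion of $M$ is a $\Gamma_F$-invariant element $c\in\mathbf H\otimes M^\vee$.

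We work with continuous \'etale cohomology. The obstructions to lifting $c$ in the Hochschild--Serre spectral sequence are torsion, since $H^1(S_{\overline F},\cL_g)$ is finite and $H^3(F,-)$ is killed by $2$. So some multiple $p^ac$ lifts to a class
\[
\tilde c\in H^2(S,\cL_g(1)\otimes M^\vee).
\]
After multiplying $\tilde c$ by a further power of $p$, and increasing $a$ accordingly, the following hold for \emph{every} good $q$.
\begin{enumerate}
\item[(a)] For $m\in M$, the class $\tilde c(m)$ on $S_K$ is the restriction of $p^am\in H^2(\cS,\cL_g(1))$.
\item[(b)] The class $\pr\zeta^*\tilde c$ vanishes on $X_{\overline F}$.
\end{enumerate}
For (a), note that the difference of the two classes lies in $H^1(K,H^1(S_{\overline K},\cL_g(1)))$, whose exponent is bounded independently of $q$. For (b), note that $\Gamma_F$ acts on $H^2(X_{\overline F},\zeta^*\cL_g(1))\otimes E$ through its abelian action on $\pi_0(X_{\overline F})$. So $M$ maps to zero in this space, and Lemma \ref{tors} bounds the remaining torsion.

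By (b), the class $\pr\zeta^*\tilde c$ defines a \emph{Hirzebruch--Zagier class}
\[
\kappa_q\in H^1(F,\Hom(M,N)).
\]
Let $0\to\Hom(M,N')\to\mathcal E_q\to O\to0$ be the extension defined by its image modulo torsion.

\begin{proposition}\label{local}
\textup{(i)} The module $\mathcal E_q$ is unramified at every prime $v\neq q$ not above $\Sigma$.

\textup{(ii)} Let $v\mid p$. There are a finite extension $F'_v/F_v$ and a bounded interval, both independent of $q$, such that $\mathcal E_q\otimes E$ is semistable over $F'_v$ with Hodge--Tate weights in that interval.
\end{proposition}
\begin{proof}
(i) The module $\Hom(M,N')$ is torsion-free, unramified at $v$ and pure of weight $-1$. The restriction of the class to inertia lies in $\Hom(M,N')(-1)^{\Fr_v=1}$, which is zero.

(ii) Using $\zeta$ and a projective embedding, view $X$ as a closed subvariety of $S'=S\times\PP^r$. Consider the exact sequence of geometric cohomology groups, with coefficients in the pullback of $\cL_g(1)\otimes E$,
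\[
H^1_c(S')\to H^1(X)\to H^2_c(S'\smallsetminus X)\to H^2_c(S')\to H^2(X).
\]
The first arrow factors through $H^1(S')=0$. The space $M\otimes E$ embeds in the kernel of the last arrow. So the sequence gives an extension of $M\otimes E$ by $H^1(X)$. By the usual compatibility between extension classes and the Hochschild--Serre spectral sequence \cite[\S9]{Ja}, the image of its class under $\pr$ is $\pm p^{-a}\kappa_q$.

Automorphic local systems are de Rham \cite[Theorem 1.2]{LZ}. The cohomology of a smooth variety with coefficients in a de Rham local system is de Rham \cite[Theorem 1.1]{DLLZ}. By Poincar\'e duality $H^2_c(S'\smallsetminus X)$ is de Rham, and hence so is $\mathcal E_q\otimes E$.

The forms $f'$ occurring in $N$ have a fixed weight. Their conductors at $v$ are bounded independently of $q$, so only finitely many inertial types occur. By local-global compatibility \cite{Sa}, $\Hom(M,N')\otimes E$ is semistable over a fixed finite extension $F'_v$, with bounded weights. Finally, a de Rham extension of semistable representations is semistable \cite[\S6]{Be}.
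\end{proof}

\subsection{Evaluation of the residue}
Choose a lattice in $V_f$, giving $\rho:\Gamma_F\to\mathrm{GL}_2(O)$. We let $\Gamma_F$ act on $\mathrm M_2(O)$ by left multiplication through $\rho$. Choose $\delta_1,\dots,\delta_4\in\Gamma_F$ whose images form a basis of $\mathrm M_2(E)$, and put $d=\det(\tr\rho(\delta_i\delta_j))\neq0$.

\begin{lemma}\label{trace}
Let $\theta:N'\to O/p^n$ be a linear form with $\theta\circ T_v=a_v(f)\theta$ for all $v$ not above $\Sigma\cup\{\ell\}$. Then there is a $\Gamma_F$-equivariant map $\Psi:N'\to\mathrm M_2(O/p^n)$ with $\tr\circ\,\Psi=d^2\theta$. If $\theta\circ w=\epsilon\theta$, then $\Psi\circ w=\epsilon\Psi$.
\end{lemma}
\begin{proof}
Let $\mathbb T\subset\End N'$ be the $O$-algebra generated by these $T_v$. By Chebotarev's theorem the traces of the $V_{f'}$ define a continuous function $t:\Gamma_F\to\mathbb T$ with $t(\Fr_v)=T_v$. By continuity, $\theta\circ t(\delta)=\tr\rho(\delta)\,\theta$ for all $\delta\in\Gamma_F$.

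Let $(A_{ij})$ be the adjugate of the symmetric matrix $(t(\delta_i\delta_j))$. For all $\delta\in\Gamma_F$ we have, on $N'$,
\[
\det(t(\delta_i\delta_j))\,\delta=\sum_{i,j}A_{ij}\,t(\delta\delta_j)\,\delta_i .
\]
Indeed, on each $V_{f'}$ this is a polynomial identity in five $2\times2$ matrices. It holds by Cramer's rule when the $\delta_i$ are linearly independent, and hence always.

Let $(a_{ij})$ be the adjugate of $(\tr\rho(\delta_i\delta_j))$, and put
\[
\Psi_1(x)=\sum_{i,j}a_{ij}\,\theta(\delta_ix)\,\rho(\delta_j).
\]
Applying $\theta$ to the identity gives $\tr(\rho(\delta)\Psi_1(x))=d\,\theta(\delta x)$. It follows that $\Psi_1(\delta'x)-\rho(\delta')\Psi_1(x)$ is orthogonal to every $\rho(\delta)$ under the trace form. The $\rho(\delta_i)$ span a lattice containing $d\,\mathrm M_2(O)$, so this difference is killed by $d$. Thus $\Psi=d\Psi_1$ is equivariant and has trace $d^2\theta$. The last claim holds because $w$ commutes with $\Gamma_F$.
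\end{proof}

Put $\mathbf T=\Hom(M,\mathrm M_2(O))$. Fix a generator of $\Z_p(1)$, which we use to trivialize Tate twists. Since $\mathbf T$ is unramified at a good prime $q$, a class $\kappa\in H^1(F,\mathbf T/p^n)$ has a residue
\[
\partial_q\kappa\in H^1(K,\mathbf T/p^n)=\mathbf T/p^n,\qquad\text{with}\quad \Fr_q\cdot\partial_q\kappa=\ell\,\partial_q\kappa .
\]

\begin{theorem}\label{rec}
Let $q$ be a good prime with $a_q(f)\equiv\epsilon(\ell+1)\pmod{p^n}$. Then there is a $\Gamma_F$-equivariant map $\Psi:N'\to\mathrm M_2(O/p^n)$ such that the residue of $\kappa=\Psi_*\kappa_q$, viewed as a map $M\to\mathrm M_2(O/p^n)$, satisfies
\[
\partial_q\kappa\circ\Fr_q=\epsilon\,\partial_q\kappa,\qquad
\tr\circ\,\partial_q\kappa=p^{a+b}d^2(\ell-1)\,\Theta_q|_M .
\]
The constant $p^{a+b}d^2$ depends on neither $q$ nor $n$.
\end{theorem}
\begin{proof}
With coefficients in $\cL_f(1)$, consider the localization sequence
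\[
H^2_{\cX_0}(\cX)\to H^2(\cX)\to H^2(X_K)\to H^3_{\cX_0}(\cX).
\]
Since $\cX$ is regular, purity identifies $H^j_{\cX_0}(\cX)$ with the homology group $H_{4-j}(\cX_0,\cL_f)(-1)$. So the first arrow is the intersection matrix
\[
\begin{pmatrix}-\ell-1&T_q\\T_q&-\ell-1\end{pmatrix}:\cA_H^2\longrightarrow\cA_H^2 ,
\]
and the last term is the first homology of the dual graph with coefficients in $\cL_f(-1)$.

Let $\Phi\subset H^2(X_K)$ be the cokernel of this matrix. The composite of the matrix with $\varphi_\epsilon$ is $(\epsilon a_q(f)-\ell-1)\varphi_\epsilon$. Hence $\varphi_\epsilon$ induces a linear form $\Phi\to O/p^n$.

By Theorem \ref{CD}(4), the operator $u=w\Fr_q$ acts trivially on the dual graph of the tower. So it acts by $1$ on $\Phi$ and by $\ell^{-1}$ on $H^3_{\cX_0}(\cX)$. Thus $\ell u-1$ maps $H^2(X_K)$ into $\Phi$, and we may define
\[
\theta_0=\varphi_\epsilon\circ(\ell u-1):H^2(X_K)\longrightarrow O/p^n .
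\]
This form equals $(\ell-1)\varphi_\epsilon$ on $\Phi$. It satisfies $\theta_0w=\epsilon\theta_0$, and $\theta_0T_v=a_v(f)\theta_0$ for $v$ not above $\Sigma\cup\{\ell\}$.

The field $K$ has $p$-cohomological dimension one, so $H^1(K,N)$ injects into $H^2(X_K)$. Moreover $H^1(K,N)$ is the module of inertia coinvariants of $N$. Pull $p^b\theta_0$ back to $N$. By Lemma \ref{tors} the result factors through a form $\theta$ on $N'$, and Lemma \ref{trace} provides $\Psi$. The target of $\Psi$ is unramified at $q$, so $\Psi$ induces a map
\[
\Psi_K:H^1(K,N)\to\mathrm M_2(O/p^n),\qquad \tr\circ\,\Psi_K=p^bd^2\theta_0,\qquad\Psi_Kw=\epsilon\Psi_K .
\]

Let $m\in M$. By (a), the restriction of $\kappa_q$ to $K$, evaluated at $m$, is the image $y(m)\in\Phi$ of $p^a\pr\zeta^*m\in H^2(\cX)$. Hence $\partial_q\kappa(m)=\Psi_K(y(m))$, and its trace is $p^{a+b}d^2(\ell-1)\Theta_q(m)$. Finally, $y(\Fr_qm)=\Fr_qy(m)=wy(m)$, which gives the first formula.
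\end{proof}

\section{Vanishing of Selmer groups}

We need the following theorem of Tong Liu \cite{TL}, valid for every $p$. Let $\mathcal E$ be a lattice in a representation of the Galois group of a finite extension of $\Q_p$. Suppose that each $\mathcal E/p^m$ is a quotient of a lattice in a semistable representation, with Hodge--Tate weights in a fixed bounded interval. Then $\mathcal E\otimes\Q$ is semistable.

\begin{theorem}\label{main}
Suppose that the weights are balanced and that $L(\frac12,\Pi,r)\ne0$. Suppose given
\begin{itemize}
\item an element $\gamma\in\Gamma_F\smallsetminus\Gamma_L$ with eigenvalues $1,-1$ on $V_f$,
\item a sign $\epsilon$ that is a simple eigenvalue of $\gamma$ on $W$,
\item an absolutely irreducible $W'\subset W$ of dimension at least $3$ that contains the corresponding eigenvector.
\end{itemize}
Let $\alpha\in W'^\vee$ and $\beta\in V_f^\vee$ be non-zero forms with $\alpha\gamma=\epsilon\alpha$ and $\beta\gamma=\epsilon\beta$. Then $H^1_f(F,V')=0$ for every irreducible $V'\subset W'\otimes V_f$ on which $\lambda=\alpha\otimes\beta$ is non-zero.
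\end{theorem}
\begin{proof}
Suppose that $s\in H^1_f(F,V')$ is non-zero, and choose a cocycle representing it.

\emph{Step 1: choice of $\gamma$.} Let $\Gamma_0\subset\Gamma_L$ be the subgroup acting trivially on $W\oplus V_f$. The Lie algebra of $\Gamma_F/\Gamma_0$ is reductive and acts semisimply on $V'$. It has no invariants there, since $V'$ has weight $-1$. So its cohomology with coefficients in $V'$ vanishes, and $H^1(\Gamma_F/\Gamma_0,V')=0$ by Lazard's comparison theorem. Hence $s(\Gamma_0)$ is non-zero, and it spans $V'$ by irreducibility. For $\delta\in\Gamma_0$ we have $s(\delta\gamma)=s(\delta)+s(\gamma)$. Replacing $\gamma$ by a suitable $\delta\gamma$, we may assume that
\begin{equation}\label{nz}
\lambda(s(\gamma))\neq0 .
\end{equation}

\emph{Step 2: passage to the limit.} By Chebotarev's theorem there are good primes $q_n$, of norms $\ell_n$, and places above them, such that $\Fr_{q_n}\to\gamma$ in the Galois group of the maximal extension of $F$ unramified at the finite places outside $\Sigma$. Then $\ell_n\to-1$ and $a_{q_n}(f)\to0$. Passing to a subsequence, we may assume that $a_{q_n}(f)\equiv\epsilon(\ell_n+1)\pmod{p^n}$. Let $\kappa_n\in H^1(F,\mathbf T/p^n)$ be the class given by Theorem \ref{rec}.

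The modules $\mathbf H_g$, $\mathbf T$ and $H^1(F_v,\mathbf T)=\varprojlim H^1(F_v,\mathbf T/p^m)$ are finitely generated over $O$ and independent of $n$. Along a further subsequence we therefore have limits
\[
\Theta_{q_n}\to\Theta,\qquad z_{q_n}\to z,\qquad \partial_{q_n}\kappa_n\to\partial\in\mathbf T,\qquad
\mathrm{loc}_v\kappa_n\to\kappa^{(v)}\in H^1(F_v,\mathbf T)\quad(v\mid p).
\]

\emph{Step 3: the residue.} By Lemma \ref{theta}, $\Theta\gamma=\epsilon\Theta$ and $\Theta(z)=-2(\epsilon\tr(\gamma|W)-2)\mathcal P$. Since $\epsilon$ is a simple eigenvalue, Lemma \ref{eig}(i) gives $\tr(\gamma|W)\neq2\epsilon$. So $\Theta\ne0$. The form $\Theta$ kills the generalized eigenspaces of $\gamma$ for eigenvalues other than $\epsilon$, and the $\epsilon$-eigenspace lies in $M\otimes E$. Hence $\Theta|_M\ne0$. Theorem \ref{rec} now gives
\[
\tr\circ\,\partial=-2p^{a+b}d^2\,\Theta|_M\neq0,\qquad \partial\circ\gamma=\epsilon\,\partial,\qquad \gamma\cdot\partial=-\partial .
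\]

The representation $\mathbf T\otimes E$ is a sum of copies of $W'^\vee\otimes V_f$. Choose an equivariant map from $\mathbf T$ to a lattice $T\subset W'^\vee\otimes V_f$ that does not kill $\partial$. The last two relations show that the image of $\partial$ is $\alpha\otimes e$, where $e\in V_f$ is a non-zero vector with $\gamma e=-\epsilon e$. Under the natural pairing
\[
(W'^\vee\otimes V_f)\times(W'\otimes V_f)\to E(1),
\]
this vector corresponds to a non-zero multiple of $\lambda$.

\emph{Step 4: the places above $p$.} Let $v\mid p$, and let $\mathcal E$ be the extension of $O$ by $\mathbf T$ defined by $\kappa^{(v)}$. Fix $m$. For $n$ large, $\mathcal E/p^m$ is the pushout of $\mathcal E_{q_n}/p^m$ along the map $\Hom(M,N')/p^m\to\mathbf T/p^m$ induced by $\Psi$. So it is a quotient of the lattice $\mathbf T\oplus\mathcal E_{q_n}$. By Proposition \ref{local}(ii) and Tong Liu's theorem, $\mathcal E\otimes E$ is semistable over a finite extension of $F_v$. Hence $\kappa^{(v)}$ lies in $H^1_g(F_v,\mathbf T\otimes E)$, which equals $H^1_f(F_v,\mathbf T\otimes E)$ by \eqref{pure}.

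\emph{Step 5: reciprocity.} Push all classes forward to $T$. Multiply $s$ by a power of $p$ so that its cocycle takes values in $T^\vee(1)$. By \eqref{pure} we may also assume that it is locally trivial at the real places and at the places above $\Sigma\smallsetminus\{p\}$.

The sum over all places of the local Tate pairings of $\kappa_n$ with $s$ is zero in $O/p^n$. At a prime $v\neq q_n$ not above $\Sigma$ both classes are unramified, by Proposition \ref{local}(i), so the pairing vanishes. At $q_n$ the class $s$ is unramified, and the pairing is $\pm\langle\partial_{q_n}\kappa_n,s(\Fr_{q_n})\rangle$. Letting $n\to\infty$, we obtain
\[
\pm\langle\partial,s(\gamma)\rangle+\sum_{v\mid p}\langle\kappa^{(v)},\mathrm{loc}_vs\rangle_v=0 .
\]
The sum over $v\mid p$ vanishes by Step 4, since the Bloch--Kato local conditions annihilate each other \cite[Proposition 3.8]{BK}. The first term is non-zero by Step 3 and \eqref{nz}. This is a contradiction.
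\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Since $L\not\subset F(V_f)$, there is an element $\gamma\notin\Gamma_L$ that acts on $V_f$ as a complex conjugation. By Lemma \ref{eig}(i) its eigenvalues on $W$ are $1,-1,\nu,\nu^{-1}$. Any sign $\epsilon\neq\nu$ is a simple eigenvalue. Apply Theorem \ref{main} with $W'=W$ and $V'=V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Fix $p$ and a prime $v_0$ of $F$ dividing neither $p$ nor the levels. The root number of a quadratic twist $f\otimes\eta$ depends only on the components of $\eta$ at the real places and at the primes dividing the level of $f$. So some totally even quadratic character ramified at $v_0$ gives root number $+1$. By the theorem of Friedberg and Hoffstein \cite[Theorem B]{FH}, there is a quadratic character $\eta$ with the same components at all these places and with $L(\frac12,f\otimes\eta)\neq0$.

Let $L$ be the totally real field cut out by $\eta$, and let $g$ be the base change of $h$ to $L$. The weights are balanced, $W=\Ad V_h\oplus\eta$, and
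\[
L(\tfrac12,\Pi,r)=L(\tfrac12,\Ad h\times f)\,L(\tfrac12,f\otimes\eta)\neq0 .
\]
Since $L$ is ramified at $v_0$, there is an element $\gamma\notin\Gamma_L$ that acts on $V_f\oplus V_h$ as a complex conjugation. Its eigenvalues are $1,-1,-1$ on $\Ad V_h$ and $-1$ on $\eta$. So Theorem \ref{main} applies with $\epsilon=1$ and $W'=\Ad V_h$. It remains to check that $\lambda$ is non-zero on each irreducible summand of $\Ad V_h\otimes V_f$.

The representation $\End(\Ad V_h)$ is the sum of $1$, $\Ad V_h$ and an absolutely irreducible representation of dimension $5$. As in Lemma \ref{eig}(ii), it follows that $\Ad V_h\otimes V_f$ is irreducible unless $\Ad V_h\cong\Ad V_f$. In that case it is $(\Sym^3V_f)(-1)\oplus V_f$. Let $e_+,e_-$ be eigenvectors of $\gamma$ in $V_f$ for $1$ and $-1$. Then $\lambda$ is the coefficient of $e_+e_-\otimes e_+$. The two summands contain respectively
\[
2e_+e_-\otimes e_++e_+^2\otimes e_-\qquad\text{and}\qquad e_+e_-\otimes e_+-e_+^2\otimes e_- ,
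\]
so $\lambda$ is non-zero on both.
\end{proof}

\end{document}
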